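\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Bounded stabilization for Galois covers]{Bounded stabilization for the components of the moduli space of Galois covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homological invariant of Catanese, L\"onne and Perroni classifies finite group actions on curves up to a bounded stabilization. There is an absolute constant $k$ such that two connected $G$-covers with the same base genus and the same invariant become topologically equivalent when $k$ trivial handles are added to the base. The constant depends neither on the finite group $G$, nor on the genus, nor on the branching. It cannot be taken to be zero, however large the genus is.
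\end{abstract}

\maketitle

\section{Introduction}

This paper is about the moduli spaces of curves with an effective action of a finite group $G$. The locus $M_g(G)\subset M_g$ of these curves is a finite union of irreducible closed subsets, one for each unmarked topological type of action. The basic problem is to tell the types apart by discrete invariants.

Suppose that the quotient curve has genus $g'$ and that there are $d$ branch points. By Riemann's existence theorem, the types are the orbits of $\Aut(G)$ and of the mapping class group $\Map(g',d)$ on the set $HS(G;g',d)$ of \emph{Hurwitz generating systems}. These are the generating vectors
$$v=(c_1,\dots,c_d;a_1,b_1,\dots,a_{g'},b_{g'}),\qquad c_j\ne1,\qquad \prod c_j\prod[a_i,b_i]=1 .$$

Catanese, L\"onne and Perroni \cite{CLP1} attached the following invariant to $v$. Write $G=F/R$, with $F$ free on symbols $\hat x$, $x\in G$. Let $\Gamma$ be the union of the conjugacy classes of the $c_j$. Let $R_\Gamma$ be normally generated by $[F,R]$ and by the elements $\hat a\hat b\hat c^{-1}\hat b^{-1}$ with $a\in\Gamma$ and $ab=bc$. Then
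$$\e(v)=\prod\hat c_j\prod[\hat a_i,\hat b_i]\ \in\ G_\Gamma=F/R_\Gamma .$$
This element is constant on mapping class group orbits, and it determines how many $c_j$ lie in each conjugacy class. For $d=0$ it is the class of the cover in $H_2(G)$. Its class modulo $\Aut(G)$ is denoted by $\hat\e(v)$.

The invariant $\hat\e$ is complete for abelian groups and for free actions of split metacyclic groups \cite{Ed}, and for dihedral groups \cite{CLP1}. It is not complete in general. In fact the characteristic quotients of surface groups found by Funar and Lochak \cite{FL} show that it fails to be complete in every large genus, already for simple groups (Remark \ref{sharp}).

What does hold for every $G$ is a stable statement. Let $v^k$ be $v$ followed by $2k$ entries equal to $1$; this adds $k$ handles with trivial monodromy to the base. Livingston \cite{Li} proved for $d=0$ that $\e(v)=\e(w)$ implies the equivalence of $v^k$ and $w^k$ for \emph{some} $k$ (see also \cite{Z}). Dunfield and Thurston \cite{DT} deduced that the invariant is complete when $g'$ is large in terms of $G$. Both results were extended to branched covers in \cite{CLP2}; see also \cite{Sa}. In these proofs $k$ is governed by the number of handles of a bordism between the two covers, or by the length of a relation in $G$, and no bound on it is obtained.

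Our main result, Theorem \ref{main}, is that $k$ need not depend on anything:

\begin{quote}\emph{There is an absolute constant $k$ such that, for every finite group $G$, all $g',d$ and all $v,w\in HS(G;g',d)$, the systems $v^k$ and $w^k$ have the same unmarked topological type if and only if $\hat\e(v)=\hat\e(w)$.}\end{quote}

Thus, for all finite groups and in all genera, $\hat\e$ is a complete invariant of the covers which have $k$ trivial handles. This includes groups which need almost $2g'$ generators. We prove in fact that every \emph{bordism class} between two covers is represented by a mapping class of the $k$-fold stabilization; the induction needs this stronger form.

The proof runs along a chief series, as does Dunwoody's theorem on Nielsen equivalence in solvable groups \cite{Du}. There are two difficulties. First, a bound is needed which is uniform over all simple groups. Second, the trivial handles used to treat one non-abelian chief factor are no longer trivial on the factors below it, so a direct induction spends new handles at each step. Sections 5 and 6 remove this loss. The proof uses the classification of finite simple groups and a compactness argument, and it does not give a numerical value of $k$.

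\medskip

The paper is organized as follows. Section 2 restates the problem in terms of bordisms of bounded width. Section 3 treats simple groups, and Section 4 a single chief factor. In Section 5 we obtain a bound which depends only on the number of generators of $G$. In Section 6 we apply it to subgroups with boundedly many generators and prove the main theorem. The Appendix lists the homeomorphisms that are used.

\section{$G$-surfaces and their bordisms}

In this section $G$ is any discrete group. Homology has integer coefficients unless stated otherwise, and $[a,b]=aba^{-1}b^{-1}$.

\begin{definition}
Let $\Sigma$ be a compact connected oriented surface of genus $g'$ with based boundary circles $\partial_0,\dots,\partial_d$, $d\ge0$. A \emph{$G$-surface} is a map $\ph\colon\Sigma\to BG$ preserving base points, up to homotopy relative to $\partial\Sigma$. Given the boundary monodromies $c_0,\dots,c_d$, it is the same as a vector of \emph{entries} $(t_1,\dots,t_d;a_1,b_1,\dots,a_{g'},b_{g'})$ with
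$$\ev(\ph):=\prod t_jc_jt_j^{-1}\prod[a_i,b_i]=c_0 .$$
Its \emph{image} is the subgroup generated by the $t_jc_jt_j^{-1}$, $a_i$, $b_i$. It is \emph{generating} if the image is $G$.
\end{definition}

A $G$-surface $w$ with $d=0$ is called a \emph{word}. Its \emph{letters} are the pairs $(a_i,b_i)$, its \emph{length} $|w|$ is its genus, and it is \emph{closed} if $\ev(w)=1$. The word $w^{-1}$ has the letters $(b_i,a_i)$ in reverse order. Juxtaposition denotes boundary connected sum along $\partial_0$. We put $e=(1,1)$, so that $\ph e^k$ is the $k$-fold stabilization of $\ph$.

Let $\ph,\psi$ have the same boundary. A \emph{bordism} $\ph\to\psi$ over $G$ is a compact oriented $3$-manifold with a map to $BG$ and with boundary $\psi\cup-\ph$, always taken up to bordism relative to the boundary. Equivalently, it is a singular $3$-chain with boundary $\psi-\ph$, modulo boundaries. Bordisms can be composed, inverted, juxtaposed and pushed forward along homomorphisms. We use two standard facts.

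\begin{itemize}
\item[(B1)] A bordism $\ph\to\psi$ exists if and only if $[\psi-\ph]=0$ in $H_2(G)$. The bordisms then form a torsor under $H_3(G)$, and juxtaposition with an identity is an isomorphism of torsors. Over a free group there is exactly one bordism $\ph\to\psi$.
\item[(B2)] By Hopf's formula, the bordism classes of words form the group $G\wedge G=[F,F]/[F,R]$. If $G$ is finite or perfect, this is the derived subgroup of a Schur cover, and the class of a word is $\prod[\tilde a_i,\tilde b_i]$.
\end{itemize}

For $K\trianglelefteq G$, a bordism is \emph{trivial modulo $K$} if its ends agree modulo $K$ and its image over $G/K$ is the identity.

The \emph{elementary} bordisms are the mapping cylinders of homeomorphisms fixing the boundary (we call them simply homeomorphisms), the \emph{insertions} $\ph\to\ph\,(x,1)$, $x\in G$, given by a $1$-handle, and their inverses, the \emph{deletions}. A bordism can be taken connected, and then it has a decomposition with handles of index $1$ and $2$ only. So it is a composite of elementary bordisms; this is the proof of Livingston's theorem in \cite{DT}.

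\begin{definition}
A bordism has \emph{width} $\le n$ if it is a composite of elementary bordisms between surfaces of genus $\le n$. It has \emph{height} $\le n$ if, moreover, all these surfaces can be taken to be generating.
\end{definition}

\begin{lemma}\label{height}
Let $\beta\colon\ph\to\psi$ be a bordism between generating surfaces of genus $g'$.
\begin{itemize}
\item[(i)] $\beta$ has height $\le g'+k$ if and only if its stabilization $\ph e^k\to\psi e^k$ is a homeomorphism.
\item[(ii)] If $G$ has $r$ generators, the height of $\beta$ exceeds its width by at most $r$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Stabilize each surface of the decomposition to genus $g'+k$. An insertion of $(x,1)$ becomes a slide (A3) along a loop with monodromy $x$, and such a loop exists because the surface is generating. The converse is clear.

(ii) Insert a letter $(x,1)$ for each generator $x$ at the start, and delete these letters at the end. This does not change $\beta$.
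\end{proof}

\begin{rem}
A fixed bordism over a fixed group $P$ has finite width, and this number bounds the width of its image under every homomorphism $P\to G$. We call these images \emph{universal} bordisms. By (B1), every identity between products of commutators in a free group gives one.
\end{rem}

The next lemma is a form of the topological interpretation of $\e$ in \cite{CLP2,Sa}.

\begin{lemma}\label{eps}
Let $v,w\in HS(G;g',d)$ satisfy $\e(v)=\e(w)$. After braid moves on $w$, the systems $v,w$ are the monodromies of two bordant $G$-surfaces with $c_0=1$.
\end{lemma}

\begin{proof}
After braid moves, the local monodromies of $w$ are conjugates $t_jc_jt_j^{-1}$ of those of $v$. This defines a $G$-surface $\psi$, and $v$ defines $\ph$, with all $t_j=1$. Under Hopf's formula $[\psi-\ph]$ is the quotient of the two products $\prod\hat t_j\hat c_j\hat t_j^{-1}\prod[\hat a_i,\hat b_i]$. These map to $\e(w)$ and $\e(v)$, so the class lies in $(R_\Gamma\cap[F,F])/[F,R]$.

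Let $Z\le F/[F,R]$ be generated by the central elements $[\hat z,\hat c_j]$ with $z\in C_G(c_j)$, and let $E$ be the quotient. Choose one $c_j$ in each class of $\Gamma$. Then each $c\in\Gamma$ has a unique lift $\tilde c\in E$ conjugate to a chosen $\hat c_j$. Define $F\to E$ by $\hat c\mapsto\tilde c$ for $c\in\Gamma$ and $\hat x\mapsto\hat x$ otherwise. This map kills $R_\Gamma$. It agrees with the projection modulo the centre, hence exactly on $[F,F]$. Therefore $[\psi-\ph]\in Z$.

Replacing $t_j$ by $t_jz$ leaves $w$ unchanged and multiplies the class by $[\hat z,\hat c_j]$. So we can make the class trivial.
\end{proof}

\section{Reduction of words in simple groups}

We quote the following results. Simple groups are understood to be non-abelian.

\begin{itemize}
\item[(F1)] There is a function $f$ such that, in a finite group with $r$ generators, every element of the derived subgroup is a product of $f(r)$ commutators \cite[Thm.~1.7]{NS}.
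\item[(F2)] There is $p_0>0$ such that two random elements of any finite simple group generate it with probability $\ge p_0$ (Dixon, Kantor--Lubotzky, Liebeck--Shalev; see \cite{LS1}). In particular, by (F1), every element of a finite quasisimple group is a product of $\kappa:=f(2)$ commutators.
\item[(F3)] If $S$ is quasisimple of Lie type over $\mathbb F_q$, $x$ is non-central and $\chi\neq1$ is irreducible, then $|\chi(x)|/\chi(1)=O(q^{-1/2})$ \cite{Gl}. The proportion of elements of $S$ which are not semisimple is $O(1/q)$ \cite{GL}.
\item[(F4)] The sum $\sum_\chi\chi(1)^{-2}$ is bounded over all finite quasisimple groups \cite[Thm.~1.1]{LS2}.
\end{itemize}

\begin{definition}
A group has property $R(h,W)$ if every word of length $h+1$ is joined to a word of length $h$ by a bordism of width $\le W$.
\end{definition}

This property passes to quotients and implies $R(h+1,W+1)$. It allows us to shorten a word of length $L\geq h$ to length $h$ with width $\le L+W$.

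\begin{prop}\label{simple}
There are absolute constants $h,W$ such that every finite direct product of finite simple groups has $R(h,W)$.
\end{prop}

Any one finite quasisimple group has $R(\kappa,W)$ for some $W$, by (B2) and (F2). So finitely many groups can always be ignored. We consider three cases in turn.

\medskip

\noindent\textbf{Case 1: quasisimple groups $S$ of Lie type of bounded rank.}
Here the constants may depend on the bound for the rank, and $o(1)$ refers to $|S|\to\infty$. We first shorten almost all words, and then pass to all words by random self-correction, as in \cite{BLR}.

Choose $b\in S$ uniformly, then $y\in\langle b\rangle$ uniformly, and let $\mu$ be the law of $y$. There are boundedly many classes of maximal tori. Each torus $A$ is abelian with at most $r=O(1)$ generators, has order at least a constant times $q$, and has at most $|S|/|A|$ conjugates. So $b$ has order $\le t$ with probability $O(t^{r+1}/q)$. Since the centre of $S$ has bounded order, $y$ is central with probability $O(q^{-1/(r+2)})$. By (F3) there is $\delta>0$ such that $|\chi(\mu)|\le|S|^{-\delta}\chi(1)$ for all $\chi\ne1$ and all large $S$. Fix an integer $m>1+1/\delta$. Then
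\begin{equation}\label{mix}
|S|\,\mu^{*m}(1)=\sum_\chi\chi(1)^2\bigl(\chi(\mu)/\chi(1)\bigr)^m=1+o(1).
\end{equation}

For a uniformly random word $w$ of fixed length $L\ge m$, put
$$\rho(w)=|S|\cdot\Prob_z(a_1z_1\cdots a_mz_m=1),$$
where the $z_i\in\langle b_i\rangle$ are uniform and independent. The mean of $\rho$ is $1$. After substituting $a_iz_i^{-1}$ for $a_i$, its second moment is
$$|S|^2\Prob(a_1\cdots a_m=1=a_1y_1\cdots a_my_m),$$
where the $y_i$ have law $\mu$ and are independent of each other and of the $a_i$. As $\mu$ is conjugation invariant, this equals \eqref{mix}. Hence $\rho\to1$ in $L^2$.

Let $Z_L$ be the set of words of length $L$ which can be brought to length $m-1$ by homeomorphisms and deletions. It is invariant under homeomorphisms, so (A1) gives
$$\Prob(Z_{L-1})\le\Prob(Z_L\mid b_L=1)=\Prob(Z_L\mid a_1\cdots a_m=1)=\mathbb E(\rho\,1_{Z_L}).$$
The last term is $\Prob(Z_L)+o(1)$. By induction, $\Prob(Z_L)=1-o(1)$ for each fixed $L$.

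Now let $w$ be an arbitrary word of length $L=4m-3$. With $c=bab^{-1}$ we have the identities $[a,b]=[a,y][yb^{-1},c]$ and
$$[a,b]=[aya^{-1},xa^{-1}]\cdot[x,y]\cdot[yb^{-1},x]\cdot[xc^{-1},cyb^{-1}c^{-1}].$$
If $x,y$ are uniform and independent, each of the four pairs on the right is uniform in $S^2$. Expand every letter of $w$ in this way, with independent $x_i,y_i$. Collect the factors of the four kinds by moving them to the left, conjugating the factor that moves. This gives a universal bordism $w\to w_1w_2w_3w_4$. The $i$-th letter of $w_j$ is the $j$-th pair above, conjugated by an element which depends only on the data of index less than $i$. So each $w_j$ is uniformly distributed. For large $S$, some choice puts all four words in $Z_L$. This proves $R(4m-4,W)$ with $W$ independent of $S$.

\medskip

\noindent\textbf{Case 2: alternating and classical groups of large degree.}
Let $\mathcal S$ consist of the quasisimple groups among $A_n$, $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$ and $\Omega_n^\pm(q)$, with $q$ odd for orthogonal groups of odd dimension. We call $n$ the degree. By Case 1 we can fix $h\ge3\kappa+6$ and $W_0$ such that $R(h,W_0)$ holds for the members of $\mathcal S$ of degree $\le10^5$, and for all simple groups which are not quotients of members of $\mathcal S$.

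\begin{lemma}\label{descent}
There is a constant $C$ such that every $S\in\mathcal S$ of degree $n>10^5$ has a subgroup $H\in\mathcal S$ of smaller degree with the following properties.
\begin{itemize}
\item[(i)] Every word of length $h+1$ in $S$ is joined with width $\le C$ to a word $uv$, where $|u|=\kappa$ and $v$ is a word in $H$.
\item[(ii)] Every word of length $3$ in $H$ is joined over $S$, with width $\le C$, to a word of length $2$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $b=2\lfloor n/200\rfloor$. We define \emph{frames}, and when two of them are \emph{disjoint}. For $A_n$, a frame is an injection of a $b$-set into $\{1,\dots,n\}$, and disjointness refers to the images. For a group preserving a form on $V$, it is an isometric embedding of the hyperbolic space of dimension $b$, and disjoint means orthogonal. For $SL(V)$, it is a pair $\iota\colon\mathbb F_q^b\to V$, $\pi\colon V\to\mathbb F_q^b$ with $\pi\iota=\id$, and disjoint means $\pi\iota'=0=\pi'\iota$.

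Fix $86$ pairwise disjoint frames, and let $S_j$ be the stabilizer of the first $j$ of them. It belongs to $\mathcal S$ and has degree $n-jb$. For $j\le84$, the frames in the natural set or space of $S_j$ have two properties.

First, $S_j$ is transitive on frames, on ordered disjoint pairs and on ordered disjoint triples. For forms this is Witt's theorem; the sign, determinant, spinor norm or Dickson invariant is corrected on the complement.

Second, any four frames are disjoint from some fifth frame. For forms, their common orthogonal space contains a non-degenerate subspace of dimension at least $n-jb-8b\ge b+2$, hence a frame. For $SL$, take a $b$-dimensional subspace of the four kernels which meets the sum of the four images trivially, and a projection onto it killing that sum. For $A_n$ the claim is clear.

Let $H=S_{85}$. Its degree is at most $0.16\,n$, so the natural set or space of $S$ contains four disjoint copies of that of $H$, with room to spare. Hence there is $\sigma\in S$ such that the groups $\sigma^iH\sigma^{-i}$, $0\le i\le3$, commute pairwise.

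Suppose that no $C$ works, and take an ultraproduct, denoted by a star, of a sequence of counterexamples. A bordism over $S^*$ is a finite composite of elementary ones, so it descends to almost all factors with the same width. It is therefore enough to prove (i) and (ii) over $S^*$ without any bound. The two properties of frames pass to the ultraproduct, and the groups $S_j^*$ are perfect by (F2).

(i) We use Quillen's stability argument. Let $\mathcal X$ be the semi-simplicial set of tuples of pairwise disjoint frames for $S_j^*$. By the second property $\mathcal X$ is connected, an edge path of length three is homologous to one of length two, and a loop of length at most four bounds. So $H_1(\mathcal X)=0$, and the equivariant homology $H_2^{S_j^*}(\mathcal X)$ maps onto $H_2(S_j^*)$. In the spectral sequence of the action \cite[VII.7]{Br} we have $E^1_{1,1}=H_1(S^*_{j+2})=0$. Also $E^2_{2,0}=0$, since there is one orbit in dimensions one and two and the differential is $1-1+1$. Hence $H_2(S^*_{j+1})\to H_2(S_j^*)$ is onto, and so is $H_2(H^*)\to H_2(S^*)$. Given $w$, choose $u$ of length $\kappa$ with $\ev(u)=\ev(w)$, and represent $[w-u]$ by a closed word $v$ in $H^*$.

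(ii) This is the displacement trick of \cite{BIP}. We work in the universal central extension of $S^*$, where the preimages of commuting perfect subgroups commute. Let $\gamma_1,\gamma_2,\gamma_3$ be commutators in the preimage of $H^*$. Write $x^{(i)}=\sigma^ix\sigma^{-i}$ and $z=(\gamma_1\gamma_2\gamma_3)(\gamma_2\gamma_3)^{(1)}\gamma_3^{(2)}$. Then
$$\gamma_1\gamma_2\gamma_3=[z,\sigma]\cdot\gamma_1^{(1)}\gamma_2^{(2)}\gamma_3^{(3)} .$$
The last three factors lie in commuting subgroups, so their product is a single commutator. Now apply (B2).
\end{proof}

Assume that $H$ has $R(h,W)$, and take $uv$ as in (i). Over $H$, the word $v$ can be shortened to length $\le h$ with width $\le C+W$. By (A1) we may use only twists on two adjacent letters, and insertions and deletions at the end of the word.

We imitate this process over $S$ in packed form. Cut each intermediate word into consecutive triples, starting from the left, and replace each complete triple by two letters using (ii). To perform one step, unpack the at most two triples involved, perform the step, and pack again. The resulting width is at most $\frac23W+C'$, where $C'$ is an absolute constant. The final length is at most $\kappa+\frac23h+1\le h$. So $S$ has $R(h,\frac23W+C')$. By induction on the degree, all members of $\mathcal S$ have $R(h,\max(W_0,3C'))$. Hence so do all finite simple groups.

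\medskip

\noindent\textbf{Case 3: products.}
Let $w$ be a word of length $\le h+1$ in $A\times B$, where $A$ is a product of simple groups, and let $w_A,w_B$ be its components. There is a universal bordism $w\to w_Aw_B$. Indeed, over a product $F_1\times F_2$ of free groups the obstruction lies in $H_1(F_1)\otimes H_1(F_2)$, and it dies when each generator of $F_1$ is replaced by a product of $\kappa$ commutators.

Given a word of length $h+1$ in $T_1\times\dots\times T_m$, split off one component at a time, shorten it, and merge it with the components already shortened. At most three words are present at any time, so the width is bounded independently of $m$. This completes the proof of Proposition \ref{simple}. \qed

\section{Bordisms which are trivial modulo a chief factor}

From now on $G$ is finite and $h$ is as in Proposition \ref{simple}. In this section \emph{bounded} means bounded by an absolute constant. We prove the following result.

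\begin{prop}\label{vertical}
There is an absolute constant $c$ with the following property. Let $N$ be a minimal normal subgroup of $G$, and let $\beta\colon\ph\to\psi$ be a bordism between generating surfaces of genus $g'$ which is trivial modulo $N$. Then $\beta$ has height $\le g'+c$.
\end{prop}

We need two lemmas. The first, a variant of the diamond lemma, turns the ability to shorten words into a bound for all bordisms.

\begin{lemma}\label{peak}
Fix a set of letters and a family of bordisms, called rules, between words in these letters. Assume that the family is closed under inversion, that each rule has width $\le W$, and that its ends have lengths $\le h+1$ differing by at most one. Assume also that each word of length $h+1$ is shortened by some rule. Then every composite of rules, applied to subwords, between words of length $\le5h+5$ has width $\le5h+5+W$.
\end{lemma}

\begin{proof}
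Suppose that the maximal length $n$ along the composite exceeds $5h+5$. Consider a step with an end of length $n$. There are $h+1$ consecutive letters which this step does not touch, and rules on disjoint subwords commute. So the step equals the following composite: shorten these letters, perform the step, undo the shortening.

After these replacements, a word of length $n$ occurs only between an inverse shortening and a shortening. There are $h+1$ consecutive letters which neither of the two touches. Shorten them before this pair of steps and restore them afterwards. The bordism is unchanged, and now all lengths are less than $n$. Repeat until all lengths are at most $5h+5$.
\end{proof}

\begin{lemma}\label{free}
Let $N$ be a finite minimal normal subgroup of a group $G_1$ such that $G_1/N$ is free.
\begin{itemize}
\item[(i)] Every word of length $h+1$ in $N$ is joined to a word of length $h$ in $N$ by a bordism over $G_1$ of bounded width.
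\item[(ii)] Every bordism over $G_1$ from a word $w$ in $N$ of length $\le h$ to the empty word has bounded width.
\end{itemize}
\end{lemma}

\begin{proof}
For a closed word $u$ and $x\in G_1$, the free homotopy which moves the corresponding closed surface along $x$ gives a bordism $u\to xux^{-1}$. We call it a \emph{translation}. For $|u|\le h$ it is universal, being defined over the free product of a surface group and $\ZZ$.

(i) If $N$ is non-abelian, use Proposition \ref{simple}. If $N$ is abelian, written additively, we shorten two letters $(a,b)(a',b')$ to one. A letter with first entry $0$ is homeomorphic to one which can be deleted, so assume $a\ne0$. By minimality, $a'$ is a sum of conjugates of $a$. Over $\ZZ^3$ there are bordisms
$$(x+x',y)\to(x,y)(x',y),\qquad (x,y)(x,y')\to(x,y+y').$$
Split off one summand of $a'$ as a new letter, translate this letter so that its first entry is $a$, and merge it with the first letter. Repeat until $a'=0$.

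(ii) The space $BG_1$ is obtained from $BN$ by attaching a cylinder $BN\times[0,1]$ for each free generator. Make the bordism transverse to the middle levels and cut along them. This writes it as a bordism over $N$ from $w$ to a word $w\prod u_j^{-1}u_j$, followed by translations of the closed words $u_j$, followed by a bordism over $N$.

Translations are natural with respect to bordisms over $N$. Every closed word is bordant over $N$ to a product of closed words of length $\le h$: this is Proposition \ref{simple} if $N$ is non-abelian, and otherwise every letter is closed. So only translations of length $\le h$ are needed. Apply Lemma \ref{peak} to the letters in $N$. The rules are these translations, the shortenings from (i), the twists on two adjacent letters, the insertions, and their inverses.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vertical}]
Let $x,y$ generate a minimal non-trivial normal subgroup of $N$. We insert $(x,1)(y,1)$ at the start, delete these letters at the end, and omit them from the notation. A surface is then generating as soon as it is generating modulo $N$.

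Build $Y=B(G/N)$ from $\Sigma$ by attaching cells of dimension $\ge2$, so that the common reduction of $\ph$ and $\psi$ is the inclusion. Let $X=BG\to Y$ be the fibration with fibre $BN$, and let $X_1$ be its part over $\Sigma$. Then $X_1=BG_1$, where $G_1=G\times_{G/N}\pi_1(\Sigma)$ is as in Lemma \ref{free}. We regard $\ph$ and $\psi$ as sections of $X_1\to\Sigma$ which agree on $\partial\Sigma$.

The bordism $\beta$ has a class in $H_3(X,X_1)$, and this class vanishes if and only if $\beta$ comes from a bordism over $G_1$. The pair $(Y,\Sigma)$ has no cells of dimension $\le1$, so the Serre spectral sequence gives an exact sequence
\begin{equation}\label{serre}
H_2(Y,\Sigma;H_1(N))\to H_3(X,X_1)\to H_3(Y,\Sigma).
\end{equation}
By hypothesis the class of $\beta$ maps to zero on the right.

We shall factor $\beta$ as a bordism $\ph\to\psi w$ of height $g'+O(1)$, where $w$ is a word in $N$ of length $\le h$, followed by a bordism $\psi w\to\psi$ over $G_1$. By (B1) the second factor can be supported on $w$, and then Lemma \ref{free}(ii) finishes the proof.

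\emph{Suppose that $N$ is non-abelian.} By \eqref{serre}, $\beta$ is defined over $G_1$. Write $\ph$ as a product of annuli $(t_j;c_j)$ and of letters. The corresponding piece $p'$ of $\psi$ is obtained from the piece $p$ of $\ph$ by multiplying its entries by products of $\kappa$ commutators of elements of $N$. Regard the data of $p$ and these elements as generators of a free group, and let $K$ be the normal closure of the latter. Then $\ev(p')^{-1}\ev(p)\in[K,K]$. So there is a universal bordism $p\to p'u$, where $u$ is a word in $N$ of bounded length.

Apply it to one piece after another. While $p$ is being changed, keep letters $(z,1)$ for the at most two generators $z$ of its image, so that the surface stays generating. After each change, move $u$ to the end by (A2), and shorten the word in $N$ which has accumulated there by Lemma \ref{free}(i). All of this takes place over $G_1$, and it gives the required factorization.

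\emph{Suppose that $N$ is abelian.} By \eqref{serre}, the class of $\beta$ is a sum of classes of solid tori $D\times a$, where $D$ is a $2$-cell of $Y$, attached along a loop $\gamma$, and $a\in N$. We realize these classes one at a time, starting each time from a surface $\psi'w$, where $\psi'$ is a section and $w$ is a word in $N$ of length $\le h$.

Insert $(a,1)$ after $\psi'$ and apply the homeomorphism $\sigma_\gamma$ of (A3) over $G_1$. Reducing modulo $N$ shows that the result is $\psi''(a,z)w$, where $\psi''$ is a section and $z\in G_1$ lies over $\gamma$. The image $z'$ of $z$ in $G$ lies in $N$, and $z$ centralizes $N$. So $(a,z)$ is closed, and over $G$ it is the same letter as $(a,z')$. The homotopy in $X$ between these two tori contracts $\gamma$ across $D$, so its class in $H_3(X,X_1)$ is $\pm D\times a$. Replacing $a$ by $-a$ if necessary, we get the sign we want. Now shorten $(a,z')w$ by Lemma \ref{free}(i).

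When all the solid tori are used up, what remains of $\beta$ is a bordism $\psi'w\to\psi$ over $G_1$. The map $H_2(X_1)\to H_1(\Sigma;N)$ of the spectral sequence of $X_1\to\Sigma$ kills $[w]$. Up to sign, it sends $[\psi-\psi']$ to the Poincar\'e dual of the difference class of the two sections in $H^1(\Sigma,\partial\Sigma;N)$. Hence the difference class vanishes, and $\psi'=\psi$.
\end{proof}

For an abelian chief factor, the added handles need only be trivial modulo $N$.

\begin{cor}\label{abelian}
Let $N$ be an abelian minimal normal subgroup of $G$, and let $w$ be a word in $N$ of length $k\ge c+2$. If $\ph w$ and $\psi$ are generating, every bordism $\ph w\to\psi e^k$ which is trivial modulo $N$ is a homeomorphism.
\end{cor}

\begin{proof}
By (A1) and (A4), homeomorphisms which are trivial modulo $N$ act on $w$ through $Sp(2k,\ZZ)$, and they conjugate any single letter by any element of $G$. Combining these, we obtain the moves
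$$a_j\mapsto a_j+x\cdot a_i,\qquad b_i\mapsto b_i-x^{-1}\cdot b_j\qquad(i\ne j,\ x\in G).$$
Since $N$ is an irreducible module, we can make $a_2=\dots=a_k=0$. Rotate the letters $2,\dots,k$ so that their second entries vanish, and repeat the argument on these letters. The last $k-2$ letters become trivial. Now apply Proposition \ref{vertical} and Lemma \ref{height}(i).
\end{proof}

\begin{cor}\label{layer}
Let $K_1<K$ be normal subgroups of $G$, with $K_1$ solvable and $K/K_1$ a chief factor. A bordism between generating surfaces of genus $g'$ which is trivial modulo $K$ has height $\le g'+c+2$.
\end{cor}

\begin{proof}
Use induction on $|K_1|$, starting from Proposition \ref{vertical}. Let $N\le K_1$ be a minimal normal subgroup of $G$. Modulo $N$, the $(c+2)$-fold stabilization of the bordism is a homeomorphism. Apply this homeomorphism over $G$, and apply Corollary \ref{abelian} to what remains.
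\end{proof}

\section{Groups with a bounded number of generators}

We begin with a lifting lemma. Its proof combines the counting argument of Gasch\"utz \cite{Ga} with the Frobenius formula for commutators. Bars denote images in the quotient group under discussion.

\begin{lemma}\label{lift}
Let $K\trianglelefteq G$, and let $\bar\beta\colon\bar u\to\bar v$ be a bordism between generating words of the same length in $G/K$. There is a bijection $u\mapsto v$ from the lifts of $\bar u$ to the lifts of $\bar v$ such that $u$ and $v$ have the same image $H$, and $\bar\beta$ lifts to a bordism $u\to v$ over $H$.
\end{lemma}

\begin{proof}
Let $H\le G$ satisfy $HK=G$, and put $L=H\cap K$. Consider the pairs $(\xi,\eta)$, where $\xi$ is a word in $H$ and $\eta\colon\bar\xi\to\bar u$ is a bordism. Identify $(\xi,\eta)$ with $(\xi',\eta')$ if $\eta'^{-1}\eta$ lifts to a bordism $\xi\to\xi'$ over $H$. Let $E_H$ be the rational vector space with these classes as a basis. The group $L\wedge L$ acts on it by appending words. Put
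$$\mu_H=\sum_u(u,\id),\qquad \nu_H=\sum_v(v,\bar\beta^{-1}),\qquad s=\sum_{a,b\in L}a\wedge b,$$
where $u$ and $v$ run over the lifts with entries in $H$.

By Lemma \ref{height}, the $n$-fold stabilization of $\bar\beta$ is a homeomorphism for some $n$. It matches the lifts of $\bar ue^n$ with those of $\bar ve^n$, so $\mu_Hs^n=\nu_Hs^n$. In the group algebra of a Schur cover $\tilde L$, the element $s$ is a positive multiple of $\sum_{a,b\in\tilde L}[a,b]$. This sum acts on the irreducible representation $\chi$ by the scalar $(|\tilde L|/\chi(1))^2$. So $s$ is invertible in $\mathbb Q[L\wedge L]$, and $\mu_H=\nu_H$.

Split both sums according to the image $H'\le H$ of the lift. By induction on $|H|$, using the natural maps $E_{H'}\to E_H$, the parts with image exactly $H$ are equal. This gives the bijection.
\end{proof}

Put $\ell(r)=f(r)+2r$. If $G$ has $r$ generators, so does a Schur cover of $G$. By (B2) and (F1), every word in $G$ is then bordant to one of length $f(r)$, and hence to a generating word of length $\ell(r)$.

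\begin{cor}\label{absorb}
Let $G$ have $r$ generators and let $K\trianglelefteq G$. Let $u,u'$ be words which agree modulo $K$, and let $v$ be a word of length $\ell(r)$ which is generating modulo $K$. Then there are a generating word $v'$ and a bordism $uv\to u'v'$ which is trivial modulo $K$. The same holds for $vu\to v'u'$.
\end{cor}

\begin{proof}
Put $\xi=u'^{-1}uv$. There are universal bordisms $uv\to u'\xi$ and $\bar\xi\to\bar v$. Choose a bordism from $\xi$ to a generating word $\xi_0$ of length $\ell(r)$. By Lemma \ref{lift}, the composite $\bar\xi_0\to\bar\xi\to\bar v$ lifts to a bordism $\xi_0\to v'$ with $v'$ generating. Modulo $K$, the composite $uv\to u'\xi\to u'v'$ is the image of a self-bordism over a free group, so it is the identity. The other order is symmetric.
\end{proof}

\begin{prop}\label{bounded}
For every $r$ there is $W(r)$ such that, for every finite group with $r$ generators, every bordism between generating words of the same length $\le r$ has height $\le W(r)$.
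\end{prop}

\begin{proof}
Write $\ell=\ell(r)$. Call a word \emph{rich} if it is a product of three generating words of length $\ell$. We prove the following by induction on $|K|$, for $K\trianglelefteq G$:

\smallskip
\emph{a bordism between rich words which is trivial modulo $K$ has width at most $3\ell+r+c+2$.}
\smallskip

\noindent A word of length $\le r$ becomes rich after insertions. So the case $K=G$, together with Lemma \ref{height}(ii), proves the proposition. The case $K=1$ is clear.

Let $\beta\colon u_1u_2u_3\to v_1v_2v_3$ be trivial modulo $K\ne1$. Corollary \ref{absorb} gives a bordism $u_1u_2\to v_1z$ which is trivial modulo $K$, with $z$ generating. By (B1), the rest of $\beta$ is supported on the last two thirds of $v_1zu_3$. So, up to symmetry, we may assume that
$$\beta=\alpha\cdot\id\colon\ uv\to u'v,\qquad |v|=\ell,$$
where both ends are rich and $\alpha$ is trivial modulo $K$.

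Choose $N\trianglelefteq G$ such that $K/N$ is a chief factor, and let bars denote reduction modulo $N$. We first construct \emph{one} lift of $\bar\alpha$ of small width. We do this inside a subgroup which meets $N$ in a nilpotent group.

Define $G=M_0>M_1>\cdots$ as follows. If $M_i\cap N$ is not contained in the Frattini subgroup $\Phi(M_i)$, choose $L_i\trianglelefteq M_i$ minimal subject to $L_i\le N$ and $L_i\not\le\Phi(M_i)$. Let $M_{i+1}$ be minimal subject to $M_{i+1}L_i=M_i$. Then $L_i\cap\Phi(M_i)$ is nilpotent, and the quotient of $L_i$ by it is a chief factor of $M_i$. Each $M_i$ satisfies $M_iN=G$, and has $r$ generators by minimality. The chain ends with a group $M$ such that $M\cap N\le\Phi(M)$.

By Lemma \ref{lift}, $\bar\alpha$ lifts to a bordism $\alpha_0$ over $M$. Both halves of each of its ends generate $M$, because $M\cap N\le\Phi(M)$. Moreover $\alpha_0$ is trivial modulo $M\cap K$, which is an extension of the chief factor $K/N$ by the nilpotent group $M\cap N$. By Corollary \ref{layer}, $\alpha_0$ has width $\le2\ell+c+2$.

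Next we climb the chain. A word of length $\ell$ with image $M_{i+1}$ is joined to one with image $M_i$ by a bordism over $M_i$ which is trivial modulo $L_i$; this is Corollary \ref{absorb} with $u,u'$ empty. Insert $r$ letters $(x,1)$ which generate $M_i$ at both ends and apply Corollary \ref{layer}. This shows that the bordism has width $\le\ell+r+c+2$. Apply these bordisms successively to each half of each end of $\alpha_0$. We obtain a lift $\alpha_1\colon w\to w'$ of $\bar\alpha$, of width $\le2\ell+r+c+2$, such that both halves of $w$ and of $w'$ generate $G$.

Finally, Corollary \ref{absorb} gives a generating word $v'$ and a bordism $uv\to wv'$ which is trivial modulo $N$. So $\beta$ factors as
$$uv\longrightarrow wv'\xrightarrow{\ \alpha_1\cdot\id\ }w'v'\longrightarrow u'v .$$
The middle arrow has the required width. The outer arrows join rich words and are trivial modulo $N$, so the induction hypothesis applies to them.
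\end{proof}

\section{The injectivity of $\hat\e$ after bounded stabilization}

We can now prove the main result.

\begin{theo}\label{main}
There is an absolute constant $k$ such that the following hold for every finite group $G$ and all $g',d\ge0$.
\begin{itemize}
\item[(i)] Every bordism between generating $G$-surfaces of genus $g'$ becomes a homeomorphism after $k$ stabilizations.
\item[(ii)] If $v,w\in HS(G;g',d)$ and $\e(v)=\e(w)$, then $v^k$ and $w^k$ are equivalent under $\Map(g'+k,d)$. Hence $\hat\e$ is injective on the unmarked topological types of given genus which are $k$-fold stabilizations.
\item[(iii)] If $G$ has $r$ generators and $g'\ge\ell(r)+k$, then every value which $\hat\e$ takes in some genus is taken by exactly one such type of genus $g'$.
\end{itemize}
\end{theo}

Part (ii) follows from (i) and Lemma \ref{eps}, by filling in the boundary circles with discs. For (iii), take a system with the given invariant. Replace the word formed by its handles by a bordant generating word of length $\ell(r)$, and stabilize to genus $g'$. By (B2) this does not change $\e$, and uniqueness is (ii).

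To prove (i), we cut a bordism into pieces to which Proposition \ref{bounded} applies. We first fix two absolute constants $s$ and $t$. Let $T$ be a finite simple group, and let $\tilde T=T\wedge T$ be its universal cover. Choose $s$ so that
\begin{equation}\label{sconst}
(1-p_0)^s+60^{\,2-2s}<\tfrac14 .
\end{equation}
By the Frobenius formula, the number of words of length $t$ in $T$ with class $z\in\tilde T$ is proportional to $\sum_\chi\chi(z)\chi(1)^{1-2t}$, where $\chi$ runs over the irreducible characters of $\tilde T$. By (F4) we can choose $t\ge\kappa+c+2$ such that $\sum_{\chi\ne1}\chi(1)^{2-2t}\le\frac13$ for all $T$. Then the sizes of the fibres of $T^{2t}\to\tilde T$ differ by a factor of at most $2$. By (F2), each fibre has at least five elements.

Put $k_1=s+t$. A \emph{local move} is a bordism supported on the last $k_1$ letters of a surface, which replaces this word by one with the same image $H$ and is defined over $H$. A \emph{move} is a local move or a homeomorphism. Moves preserve the image of the whole surface.

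\begin{prop}\label{moves}
If $\ph,\psi$ are generating $G$-surfaces of the same genus, every bordism $\beta\colon\ph e^{k_1}\to\psi e^{k_1}$ is a composite of moves.
\end{prop}

The group $H$ of a local move has $2k_1$ generators. By Proposition \ref{bounded} and Lemma \ref{height}(i), every local move becomes a homeomorphism after $W(2k_1)$ further stabilizations. So Proposition \ref{moves} implies (i), with $k=k_1+W(2k_1)$.

We prove Proposition \ref{moves} by induction on $|G|$, the trivial group being clear. Let $N$ be a minimal normal subgroup. By induction, the reduction $\bar\beta$ modulo $N$ is a composite of moves. By a \emph{lift} of a $G/N$-surface we now mean one with the same boundary as $\ph$. A homeomorphism gives a bijection between the lifts of its two ends. So does a local move, by Lemma \ref{lift} applied to the preimage of its group. We obtain a bijection
$$\Lambda\colon\{\text{lifts of }\bar\ph e^{k_1}\}\longrightarrow\{\text{lifts of }\bar\psi e^{k_1}\}$$
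such that each $\xi$ is joined to $\Lambda(\xi)$ by a composite of moves which lifts $\bar\beta$.

\medskip

\noindent\textbf{Case 1: $N$ is abelian.}
Apply these moves to $\ph e^{k_1}$. What remains of $\beta$ is trivial modulo $N$, so it is a homeomorphism by Corollary \ref{abelian}.

\medskip

\noindent\textbf{Case 2: $N$ is non-abelian.}
Write $N=T^m$ with $T$ simple; $G$ permutes the factors transitively. The surface $\Lambda(\ph e^{k_1})$ need not have any trivial letter. We show instead that trivial letters can be produced in most lifts.

Let $\mathcal L_\ph$ be the set of lifts of $\bar\ph e^{k_1}$ which are joined to $\ph e^{k_1}$ by a bordism that is trivial modulo $N$. Define $\mathcal L_\psi$ in the same way. Since $\beta$ is a lift of $\bar\beta$, the map $\Lambda$ restricts to a bijection $\mathcal L_\ph\to\mathcal L_\psi$.

The last $k_1$ letters of a lift form a word $uv$ in $N$, with $|u|=s$ and $|v|=t$. Let $u_i,v_i$, $1\le i\le m$, be the components. Let $\tau(i)$ be the $\Aut(T)$-orbit of $u_i$ if $u_i$ generates $T$, and put $\tau(i)=*$ otherwise. Call $\tau$ \emph{periodic} if it is constant on the blocks of some $G$-invariant partition of $\{1,\dots,m\}$ with blocks of size $\ge2$. Call the lift \emph{good} if $\tau(1)\ne*$ and $\tau$ is not periodic.

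\begin{lemma}\label{most}
More than half of the elements of $\mathcal L_\ph$ are good.
\end{lemma}

\begin{proof}
Given $\tau(2),\dots,\tau(m)$, at most one value of $\tau(1)$ makes $\tau$ periodic. Indeed, suppose that two periodic functions differ only at $1$. Taking indicator functions of a value, we see that the delta function at $1$ lies in $U+U'$, where $U,U'\subset\mathbb Q^m$ are the spaces of functions constant on the blocks of the two partitions. Both spaces have dimension $\le m/2$ and contain the constants. So $U+U'$ is a proper $G$-invariant subspace, and it contains no delta function.

Now fix all the data except $u_1v_1$, and fix the class of $u_1v_1$ in $\tilde T$. The lifts so obtained are bordant to each other by bordisms over $N$, so $\mathcal L_\ph$ is a disjoint union of such families. In each family, by the choice of $t$, the probability of a given $u_1$ is at most twice the uniform probability. An $\Aut(T)$-orbit has at most $|T|^2$ elements. By (F2) and \eqref{sconst}, less than half of the family fails to be good.
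\end{proof}

\begin{lemma}\label{clean}
A good lift is generating. It can be taken to a lift whose last $c$ letters are trivial by a composite of moves which is trivial modulo $N$.
\end{lemma}

\begin{proof}
Let $I$ be the image of the lift. Then $IN=G$, and $I\cap N$ projects onto the first factor, hence onto every factor. So $I\cap N$ is a product of diagonal copies of $T$, taken over the blocks of a $G$-invariant partition. The function $\tau$ is constant on these blocks, so they are points, and $I=G$.

Let $\Theta$ be the product of the alternating groups of the fibres of $T^{2t}\to\tilde T$. It is perfect, transitive on each fibre, and normalized by $\Aut(T)$. Fix a value $\tau_0\ne*$, a representative $u_0$ of this orbit, and $\theta\in\Theta$. For each $i$ with $\tau(i)=\tau_0$ there is a unique $\alpha_i\in\Aut(T)$ with $u_i=\alpha_i(u_0)$. Consider the substitution
\begin{equation}\label{gate}
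v_i\longmapsto\alpha_i\theta\alpha_i^{-1}(v_i)\quad\text{for all $i$ with }\tau(i)=\tau_0,
\end{equation}
which leaves everything else unchanged.

We claim that \eqref{gate} is given by a local move. Call $i$ full if $u_iv_i$ generates $T$. Call full indices $i,j$ linked if some automorphism of $T$ takes $u_iv_i$ to $u_jv_j$. The projection $D$ of the image of $uv$ to the full indices is the product of one diagonal copy of $T$ for each linkage class. The projection $H'$ to the other indices has no composition factor $T$. By Goursat's lemma the image is $H=D\times H'$. The substitution \eqref{gate} is invertible and $\Aut(T)$-equivariant, and it touches only indices for which $u_i$ generates. So it preserves $H'$, the linkage and the linking automorphisms, and hence it preserves $H$. Since $D$ is perfect, $H\wedge H=(D\wedge D)\times(H'\wedge H')$. The class of $uv$ in this group is unchanged, by the definition of $\Theta$. This proves the claim.

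Given $x\in G$, use (A4) to push the subsurface of $u$ along a loop with monodromy $x$ modulo $N$. This homeomorphism is trivial modulo $N$, is supported away from $v$, and replaces $\tau$ by $\tau\circ x^{-1}$. Apply \eqref{gate} and undo the push. The net result changes only $v$. It acts on $v$ by an element of $\Theta^m$ which is supported on the set $\Omega=x\,\tau^{-1}(\tau_0)$. As $\theta$ varies, we get a subgroup $\Theta_\Omega\le\Theta^m$ which projects onto each factor indexed by $\Omega$.

We isolate a single factor by taking commutators, as in \cite{Ba}. The relation ``$\tau(xi)=\tau(xj)$ for all $x\in G$'' is a $G$-invariant equivalence relation, so it is equality. Hence, for $i\ne j$, some set $\Omega$ contains exactly one of $i,j$. By transitivity all indices lie in the same positive number of the sets $\Omega$, so some $\Omega$ contains $i$ and not $j$. Therefore the iterated commutator of the groups $\Theta_\Omega$ with $i\in\Omega$ is supported on $\{i\}$. It is the whole $i$-th factor, because $\Theta$ is perfect.

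So each $v_i$ can be replaced by any word of length $t$ with the same class in $\tilde T$. By (F2) we can choose one which ends with $e^{t-\kappa}$, and $t-\kappa\ge c$.
\end{proof}

We complete the proof of Proposition \ref{moves}. By Lemma \ref{most}, applied to $\ph$ and to $\psi$, there is $\xi\in\mathcal L_\ph$ such that both $\xi$ and $\Lambda(\xi)$ are good. Factor $\beta$ as
$$\ph e^{k_1}\longrightarrow\xi\longrightarrow\Lambda(\xi)\longrightarrow\psi e^{k_1},$$
where the middle arrow is a composite of moves and the outer arrows are trivial modulo $N$. By Lemma \ref{clean}, up to moves, each outer arrow joins two generating surfaces which end with $e^c$ and is still trivial modulo $N$. It is then a homeomorphism, by Proposition \ref{vertical} and Lemma \ref{height}(i). This proves Proposition \ref{moves} and Theorem \ref{main}. \qed

\begin{rem}\label{sharp}
Some stabilization is necessary in every genus $g'\ge\ell(2)+k$. By \cite{FL}, the fundamental group of the closed surface of genus $g'$ maps onto a finite non-abelian simple group with a kernel which is invariant under all mapping classes. This kernel contains no non-separating simple loop, since otherwise it would contain all of them. By Theorem \ref{main}(iii) there is a cover with the same invariant which has a trivial handle. The two covers have different unmarked topological types. We do not know whether Theorem \ref{main}(ii) holds with $k=1$.
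\end{rem}

\section{Appendix: Some homeomorphisms of surfaces}

The following facts are standard; see \cite{FM}, and \cite[Appendix A]{CLP1} for explicit formulae for pushing maps.

\medskip

\noindent(A1) The mapping class group of the surface of a word of length $n$ is generated by Dehn twists, each of which involves at most two adjacent letters. It maps onto $Sp(2n,\ZZ)$, and it acts through this quotient on words in an abelian group. The substitution $(a_i,b_i)\mapsto(a_ib_i,b_i)$ is a twist. For $1\le m\le n$ the loop $a_1\cdots a_m$ is simple and non-separating, so some homeomorphism takes it to a conjugate of $b_n$.

\medskip

\noindent(A2) A half twist exchanges two adjacent factors of a boundary connected sum. It can be chosen to leave either one of them unchanged, and it then conjugates the other.

\medskip

\noindent(A3) Let $\ph$ be a $G$-surface on $\Sigma$ and let $\gamma\in\pi_1(\Sigma)$. Attach a $1$-handle to $\Sigma\times[0,1]$ along $\Sigma\times\{1\}$, and slide one of its feet around $\gamma$. This gives a homeomorphism of the $3$-manifold which fixes $\Sigma\times\{0\}$ and multiplies the core of the handle by $\gamma$. Its restriction to the upper boundary takes $\ph\,(1,1)$ to $\ph\,(\ph(\gamma),1)$. As a bordism it is therefore a deletion followed by an insertion.

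Exchanging the roles of the two curves of the last letter, we get a homeomorphism $\sigma_\gamma$ which takes $\ph\,(1,1)$ to $\ph\,(1,\ph(\gamma))$. It can be supported away from the first based loop of that letter, so it preserves the entry $a$ of every surface $\ph\,(a,b)$.

\medskip

\noindent(A4) In a surface $\ph u$, with $u$ a word, push the subsurface of $u$ around a loop $\gamma$ of the surface of $\ph$. The result is $\ph'\cdot xux^{-1}$, where $\ph'\equiv\ph$ and $x\equiv\ph(\gamma)$ modulo the normal closure of $\ev(u)$. In particular, a closed word is simply conjugated by $\ph(\gamma)$. If $u$ consists of trivial letters, the push is the identity bordism, because it extends over the $1$-handles which insert these letters.

\end{document}
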